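\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\set}[1]{\mathcal{#1}}
\newcommand{\m}[1]{\mathsf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\DeclareMathOperator{\Cov}{Cov}

\title{The Capacity Region of the State-Dependent\\
Degraded Broadcast Channel Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm can approximate, to within any fixed number of
bits, the capacity region of the physically degraded broadcast channel whose
state is known noncausally to the transmitter. The channels in question are
memoryless and have two receivers, finite alphabets, an IID state, and no
input constraint. The gap that Steinberg left between his inner and outer
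bounds therefore cannot be closed by any computable formula, single-letter
or otherwise.

The main step is a dimension-free converse for a Gaussian problem. It shows
that nearly optimal encoders are governed by tuples of projection matrices.
\end{abstract}

\section{Introduction}

\IEEEPARstart{W}{e} study the discrete memoryless, physically degraded
broadcast channel with a state. When the input is $x$ and the state is $s$,
the ``strong receiver'' observes $Y$, where
\begin{subequations}\label{eq:channel}
\begin{equation}
  \Pr[Y=y\,|\,X=x,S=s]=W(y|x,s).
\end{equation}
The ``weak receiver'' observes a symbol $Z$ that is produced from $Y$ alone.
It will suffice to consider the simplest form of degradation,
\begin{equation}
  Z=g(Y).
\end{equation}
\end{subequations}
All alphabets are finite. The states are independent and identically
distributed (IID) according to $P_S$. The transmitter sees the whole state
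sequence in advance, and neither receiver sees it.

Two independent uniform messages $M_y$ and $M_z$, of rates $R_y$ and $R_z$,
are sent to the strong and the weak receiver. The capacity region $\set{C}$
is the closure of the set of rate-pairs that allow a vanishing probability
of error. We call the channel \emph{rational} if $W$ and $P_S$ take rational
values, so that it can be given to an algorithm as a finite table.

Our main result is that this table does not allow $\set{C}$ to be computed,
even coarsely:

\begin{theorem}\label{thm:main}
Fix any $\Delta>0$. There is no algorithm that, for every rational channel
of the form \eqref{eq:channel}, outputs a finite set of rational rate-pairs
within Hausdorff distance $\Delta$ of $\set{C}$. Such an algorithm could be
used to decide the halting problem.
\end{theorem}
\begin{IEEEproof}
See Sections~\ref{sec:gauss}--\ref{sec:reduction}.
\end{IEEEproof}

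Steinberg \cite{steinberg} showed that $\set{C}$ contains the nonnegative
rate-pairs satisfying
\begin{equation}\label{eq:inner}
  R_z\le I(U_0;Z)-I(U_0;S),\qquad
  R_y\le I(U_1;Y|U_0)-I(U_1;S|U_0)
\end{equation}
for some $P_{U_0U_1X|S}$. Let $\set{R}_\ell$ denote this region for the
$\ell$-fold product channel, scaled by $1/\ell$.

\begin{corollary}\label{cor:bounds}
\begin{enumerate}
\item No computable function assigns to each rational channel an $\ell$ for
which $\set{R}_\ell$ is within $\Delta$ of $\set{C}$. In particular, for
each fixed $\ell$ the gap can be arbitrarily large.
\item No algorithm produces, for each rational channel, a sequence of
rational polygons that contain $\set{C}$ and converge to it.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
The auxiliary alphabets in \eqref{eq:inner} can be bounded
\cite{steinberg}, so $\set{R}_\ell$ can be approximated by a grid search.
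This gives the first claim. By Fano's Inequality with $U_0=M_z$ and
$U_1=M_y$, the union of the regions $\set{R}_\ell$ is dense in $\set{C}$.
Given convergent outer bounds, we could thus compute inner and outer bounds
until they are close, contradicting Theorem~\ref{thm:main}.
\end{IEEEproof}

The two ingredients of the model were solved long ago: the degraded
broadcast channel by Bergmans and Gallager \cite{bergmans,gallager}, and the
single-user channel with noncausal state-information by Gel'fand and Pinsker
\cite{gp}. Steinberg \cite{steinberg} combined them. He found the capacity
region when the state is known only causally, and also when it is revealed
to the strong receiver. For the model above he obtained inner and outer
bounds. Khosravi-Farsani and Marvasti \cite{km} solved the case where $Y$ is
a function of $(X,S)$. Lapidoth and Wang \cite{lw} solved every case in which
one of the outputs is such a function, with or without degradedness.
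Theorem~\ref{thm:main} shows that, once these additional assumptions are
removed, degradedness alone does not lead to a
formula.\footnote{The preprint \cite{preprint} announced a characterization
of $\set{C}$. Later work, including \cite{lw}, treats the problem as open.
Theorem~\ref{thm:main} excludes every characterization that an algorithm can
evaluate.}

Particular inner bounds are known to be loose for other broadcast problems.
Nair and Yazdanpanah \cite{ny} showed this for superposition coding with
three receivers, and Huang, Liu, and Liu \cite{hll} recently showed it for
Marton's bound. Such results leave room for a better formula. Undecidability
results are known for network coding over arbitrary networks \cite{li}, for
channels with memory \cite{epg}, and for channels assisted by entanglement
\cite{mestel}. The last of these rests on the theorem
$\mathrm{MIP}^*=\mathrm{RE}$ \cite{mipre}. We use that theorem too, in the
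form given in \cite{bcv}, although our channels and codes are classical. The
alphabets of our channels grow with the instance, and we make no claim about
alphabets of a fixed size.

The proof passes through an entropy-characterization problem in the sense of
\cite[Ch.~15]{ck}, with three observations of one sequence. Its new element
is that \emph{noncommuting matrices arise as correlations between different
letters of a block}, so that the block-length plays the role of the
dimension of a quantum strategy.

Section~\ref{sec:gauss} sets up a Gaussian problem and states its value.
The lower bound on this value is proved in Section~\ref{sec:direct} and the
upper bound in Section~\ref{sec:converse}. Section~\ref{sec:reduction}
converts the problem into finite broadcast channels and proves
Theorem~\ref{thm:main}. Section~\ref{sec:example} gives a small example. Two
facts about matrices are proved in the appendices.

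\section{A Gaussian Problem}\label{sec:gauss}

\subsection{Notation}

Logarithms are natural. Let $d=kn$. A vector in
$\Reals^d=\Reals^k\otimes\Reals^n$ consists of $n$ letters in $\Reals^k$,
and a $k\times k$ matrix acts on it letter by letter. A $d\times d$ matrix
is a $k\times k$ array of $n\times n$ blocks. Projections are orthogonal,
and $\Pi^\perp=\m{I}-\Pi$.

For a square matrix, $\tau(\cdot)$ is the trace divided by the dimension,
$|\cdot|_1$ is the mean of the singular values, and $|\cdot|_2$ is their
root mean square. For random vectors in $\Reals^d$ we write
\[
  \langle U,U'\rangle=\frac1d\,\E[U^\top U'],\qquad
  \|U\|^2=\langle U,U\rangle .
\]
Note that $|\E[UU'^\top]|_1\le\|U\|\,\|U'\|$.

The symbol $O(\cdot)$ hides only \emph{absolute} constants. In particular,
they depend neither on $n$ nor on $k$. A matrix is \emph{bounded} if its
operator norm is $O(1)$. Throughout, $\delta>0$ is a rational number smaller
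than a suitable absolute constant.

\subsection{Projections}

Let $\m{G}$ be a rational symmetric $k\times k$ matrix with
$|\m{G}_{ab}|\le 1/k$. Define
\begin{equation}
  \omega_n=\max\sum_{a,b}\m{G}_{ab}\,\tau(\m{P}_a\m{P}_b),\qquad
  \omega=\sup_n\omega_n,
\end{equation}
where the maximum is over projections $\m{P}_1,\ldots,\m{P}_k$ on
$\Reals^n$. The zero projections show that $\omega_n\ge0$.

\begin{proposition}\label{prp:omega}
An algorithm that approximates $\omega$, given $\m{G}$ and the desired
accuracy, could be used to decide the halting problem.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:omega}.
\end{IEEEproof}

We encode the $k$ projections in a single invariant subspace. Let $\m{D}$ be
diagonal with $\m{D}_{aa}=1+a/k$, let $\m{E}$ have all its entries equal to
$1/k$, and put
\begin{equation}\label{eq:FC}
  \m{T}=\m{I}+\delta\m{E},\qquad \m{F}=\m{T}\m{D}\m{T}^{-1},\qquad
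  \m{C}_{ab}=\begin{cases}
    -\m{G}_{ab}/2,& a\ne b,\\
    (\delta/k)\sum_{c}\m{G}_{ac},& a=b.
  \end{cases}
\end{equation}

\begin{lemma}\label{lem:invariant}
Some projection $\Pi$ on $\Reals^d$ satisfies $\Pi^\perp\m{F}\Pi=0$ and
$\tau(\m{C}\Pi)\ge\delta k^{-2}\omega_n-O(\delta^2)$. Every projection $\Pi$
on $\Reals^d$ satisfies
\begin{equation}
  \tau(\m{C}\Pi)\le\delta k^{-2}\omega_n
   +O\bigl(\delta^2+k\,|\Pi^\perp\m{F}\Pi|_2\bigr).
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:invariant}.
\end{IEEEproof}

Since $\m{F}=\m{D}+O(\delta)$ in operator norm, we have
$\m{I}\preceq\m{F}+\m{F}^\top\preceq5\m{I}$. Put
\begin{equation}
  \m{R}=(\m{F}+\m{F}^\top)^{1/2},\qquad
  \m{H}=\m{R}\m{F}\m{R}^{-1},\qquad
  \m{C}'=\m{R}^{-1}\m{C}\m{R}^{-1}.
\end{equation}
The matrices $\m{R}^{\pm1}$, $\m{H}^{\pm1}$, $\m{C}$, and $\m{C}'$ are
bounded. For symmetric $\m{X}$ and $\m{M}=\m{R}\m{X}\m{R}$,
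\begin{equation}\label{eq:riccati}
  (\m{H}-\m{M})(\m{H}-\m{M})^\top-\m{H}\m{H}^\top=\m{R}\,\Psi(\m{X})\,\m{R},
  \qquad
  \Psi(\m{X})\triangleq\m{X}\m{R}^2\m{X}-\m{F}\m{X}-\m{X}\m{F}^\top,
\end{equation}
and for a projection $\Pi$,
\begin{equation}\label{eq:psiproj}
  \Psi(\Pi)=-\Pi^\perp\m{F}\Pi-\Pi\m{F}^\top\Pi^\perp .
\end{equation}
These identities are an instance of the classical link between Riccati
equations and invariant subspaces \cite{willems}.

\subsection{The problem and its value}

Set
\begin{equation}
  \sigma=\delta^4/k^2,\qquad \theta=\sigma^8,\qquad \epsilon=\theta^8 .
\end{equation}
Call a pair $(A,B)$ of random vectors in $\Reals^d$ \emph{admissible} if $A$
is standard Gaussian and $B$ has a bounded density with respect to the
standard Gaussian law. The bound on the density and the joint law are
arbitrary. We think of $A$ as the state and of $B$ as the input. Let $W_t$
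be a standard Brownian motion in $\Reals^d$, independent of $(A,B)$, and put
\begin{equation}\label{eq:Zt}
  V=\m{H}(B-A),\qquad U=B+\epsilon V,\qquad Z_t=tU+W_t,\qquad Z=Z_\theta .
\end{equation}
We write $P$ for the true law, and $Q$ for the reference law under which $B$
is standard Gaussian and $Z_t=tB+W_t$. The objective is
\begin{equation}\label{eq:Phi}
  \Phi(A,B)=
  \frac{(1+\sigma^4)\,D(P_Z\|Q_Z)-2\theta\,D(P_{BZ}\|Q_{BZ})}
       {\theta^2\epsilon^2d}
  -\sigma^4\|V\|^2+\sigma^6\langle V,\m{C}'B\rangle .
\end{equation}

\begin{theorem}\label{thm:gauss}
For every $n$ the following hold.
\begin{enumerate}
\item There is an orthogonal $d\times d$ matrix $\m{L}$ such that, whenever
$A$ and $B$ are each standard Gaussian and $\|A-\m{L}B\|\le\epsilon^2$,
\begin{equation}\label{eq:direct}
  \Phi(A,B)\ge\sigma^6\bigl(\delta k^{-2}\omega_n-O(\delta^2)\bigr).
\end{equation}
\item Every admissible pair satisfies
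\begin{equation}\label{eq:converse}
  \Phi(A,B)\le\sigma^6\bigl(\delta k^{-2}\omega_n+O(\delta^2)\bigr).
\end{equation}
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Sections~\ref{sec:direct} and~\ref{sec:converse}.
\end{IEEEproof}

To see the idea, suppose that $B$ is standard Gaussian and $V=\m{M}B$. The
second divergence in \eqref{eq:Phi} charges for all of $\m{M}$, whereas to
leading order the first rewards only its symmetric part. The weights make
the two balance when $\m{M}$ is symmetric. Since $A$ must also be standard
Gaussian, $\m{M}$ must then make \eqref{eq:riccati} vanish, and the last
term of \eqref{eq:Phi} chooses among the solutions. The work lies in showing
that nonlinear codes of arbitrary length do no better.

\section{Direct Part}\label{sec:direct}

Take the invariant projection $\Pi$ of Lemma~\ref{lem:invariant}, and put
$\m{M}=\m{R}\Pi\m{R}$ and $\m{L}=\m{I}-\m{H}^{-1}\m{M}$. By
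\eqref{eq:riccati} and \eqref{eq:psiproj}, $\m{L}$ is orthogonal. If $A$ and
$B$ are as in Part~1 of Theorem~\ref{thm:gauss}, then
$\|V-\m{M}B\|=O(\epsilon^2)$, so
\begin{equation}\label{eq:d1}
  \|V\|^2=|\m{M}|_2^2+O(\epsilon^2),\qquad
  \langle V,\m{C}'B\rangle=\tau(\m{C}\Pi)+O(\epsilon^2).
\end{equation}
Since $P_B=Q_B$, the convexity of divergence gives
\begin{equation}\label{eq:d2}
  D(P_{BZ}\|Q_{BZ})\le\tfrac12\theta\epsilon^2d\,\|V\|^2 .
\end{equation}
Since Gaussian laws maximize entropy for a given covariance,
\begin{equation}\label{eq:d3}
  D(P_Z\|Q_Z)\ge\frac d2\,\tau(\Sigma-\m{I}-\log\Sigma),\qquad
  \Sigma=\frac{\m{I}+\theta\Cov(U)}{1+\theta}.
\end{equation}
Because $\m{M}$ is symmetric, $\Sigma$ is within $O(\theta\epsilon^3)$ in
$|\cdot|_1$ of
$\m{I}+\frac{\theta}{1+\theta}(2\epsilon\m{M}+\epsilon^2\m{M}^2)$. The
normalized trace in \eqref{eq:d3} is $1$-Lipschitz in $|\cdot|_1$ on
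$\{\Sigma\succeq\m{I}/2\}$. A Taylor expansion thus yields
\begin{equation}\label{eq:d4}
  D(P_Z\|Q_Z)\ge\theta^2\epsilon^2d\,\bigl(|\m{M}|_2^2-O(\theta)\bigr).
\end{equation}
Substituting \eqref{eq:d1}, \eqref{eq:d2}, and \eqref{eq:d4} into
\eqref{eq:Phi} gives $\Phi\ge\sigma^6\tau(\m{C}\Pi)-O(\theta)$, which
implies \eqref{eq:direct}.

\section{Converse Part}\label{sec:converse}

Fix an admissible pair. Since $\omega_n\ge0$, we may assume that
\begin{equation}\label{eq:assume}
  \Phi(A,B)\ge-\sigma^6 .
\end{equation}
Below, $0<t\le\theta$, and a bar denotes conditional expectation given
$Z_t$; for example, $\bar A_t=\E[A|Z_t]$.

\subsection{An integral form of the objective}

We use two standard facts. First, if a law $P$ on $\Reals^d$ has mean $u$
and covariance $\Sigma$, then
\begin{equation}\label{eq:moment}
  2D\bigl(P\,\|\,\set{N}(0,\m{I})\bigr)\ge
  u^\top u+d\,|\Sigma^{1/2}-\m{I}|_2^2 .
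\end{equation}
This follows from the maximum-entropy bound and from
$x-1-\log x\ge(\sqrt x-1)^2$. Second, for any square-integrable $U$, for
$Z_t=tU+W_t$, and for $v\ge0$, the I-MMSE relation \cite{gsv} can be written
as in \cite{verdu}:
\begin{equation}\label{eq:immse}
  D\bigl(P_{Z_t}\,\|\,\set{N}(0,t(1+tv)\m{I})\bigr)
  =\frac d2\int_0^t\Bigl\|\E[U|Z_s]-\frac{v}{1+sv}Z_s\Bigr\|^2\,
  \mathrm{d}s .
\end{equation}

Define
\begin{equation}
  \phi(t)=\frac{2D(P_{BZ_t}\|Q_{BZ_t})}{\epsilon^2d},\qquad
  \beta_t=\frac1\epsilon\Bigl(\bar B_t-\frac{Z_t}{1+t}\Bigr).
\end{equation}
Under $Q$, the law of $B$ given $Z_t$ is Gaussian with mean $Z_t/(1+t)$ and
covariance $\m{I}/(1+t)$. Applying \eqref{eq:moment} conditionally on $Z_t$,
and \eqref{eq:immse} with $v=0$ to $Z_t-tB$ conditionally on $B$, we obtain
\begin{equation}\label{eq:phi}
  \|\beta_t\|^2\le\phi(t),\qquad
  \phi'(t)=\bigl\|\E[V|B,Z_t]\bigr\|^2 .
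\end{equation}
By \eqref{eq:immse} with $v=1$,
\begin{equation}\label{eq:Phi2}
  \Phi=(1+\sigma^4)\set{J}-\frac{\phi(\theta)}{\theta}-\sigma^4\|V\|^2
   +\sigma^6\langle V,\m{C}'B\rangle,\qquad
  \set{J}\triangleq\frac1{2\theta^2}\int_0^\theta
   \|\beta_t+\bar V_t\|^2\,\mathrm{d}t .
\end{equation}

We begin with crude bounds. The integrand is at most
$\frac54\phi(\theta)+5\|V\|^2$, so \eqref{eq:assume} gives
$\phi(\theta)=O(1+\|B\|^2)$. On the other hand, \eqref{eq:moment} gives
$\|B\|^2\le2+2\epsilon^2\phi(\theta)$. Therefore
\begin{equation}\label{eq:apriori}
  \phi(\theta),\ \|B\|,\ \|V\|,\ \|\beta_t\|\ =\ O(1).
\end{equation}
In particular $D(P_B\|Q_B)=O(\epsilon^2d)$. Hence, by \eqref{eq:moment},
every random variable $T$ satisfies
\begin{equation}\label{eq:T2}
  \bigl\|\E[B|T]\bigr\|^2+\E\,\bigl|\Cov(B|T)^{1/2}-\m{I}\bigr|_2^2
  \le\frac2d\,I(B;T)+O(\epsilon^2).
\end{equation}
The same holds for $A$, without the last term.

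\subsection{A correlation bound}

Under $Q$, the squared maximal correlation of $B$ and $Z_t$ is less than
$t$. Under $P$ it may be close to one, because a divergence of order
$\epsilon^2d$ is large when $d$ is large. We show that the bound
nevertheless survives for the vectors that concern us.

Call $\Xi$ a \emph{companion} of $Z_t$ if it has $B$ as a component and
$I(\Xi;Z_t|B)=O(\epsilon d)$. The pair $(A,B)$ is a companion, since
\begin{equation}\label{eq:AZB}
  I(A;Z_t|B)\le\tfrac12t\epsilon^2d\,\|V\|^2 .
\end{equation}

\begin{lemma}\label{lem:sdpi}
If $\Xi$ is a companion and $T-Z_t-\Xi$ is a Markov chain, then
\begin{equation}
  I(T;\Xi)\le\frac{t}{1-\epsilon}\,I(T;Z_t)+O(\epsilon d).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Nelson's hypercontractive inequality \cite{nelson}, in its entropic form
\cite{cce}, states that every law $\tilde P$ satisfies
\[
  \lambda_1D(\tilde P_B\|Q_B)+\lambda_2D(\tilde P_{Z_t}\|Q_{Z_t})
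  \le D(\tilde P_{BZ_t}\|Q_{BZ_t})
\]
whenever $\lambda_1,\lambda_2\in(0,1)$ and
$(\lambda_1^{-1}-1)(\lambda_2^{-1}-1)\ge t/(1+t)$. This condition holds for
$\lambda_1=\epsilon$ and $\lambda_2=1-\epsilon t/(1-\epsilon)$. Apply the
inequality to $P_{BZ_t|T}$ and average over $T$. By the Markov property and
the chain rule,
\[
  \epsilon\,I(T;B)\le\frac{\epsilon t}{1-\epsilon}\,I(T;Z_t)
   +D(P_{BZ_t}\|Q_{BZ_t}).
\]
The last term is $O(\epsilon^2d)$ by \eqref{eq:apriori}. Finally,
$I(T;\Xi|B)\le I(Z_t;\Xi|B)=O(\epsilon d)$.
\end{IEEEproof}

\begin{lemma}\label{lem:corr}
Let $\Lambda=\m{M}_1A+\m{M}_2B$ for bounded deterministic matrices
$\m{M}_1,\m{M}_2$, and let $\Xi$ be a companion. Then
\begin{align}
  \bigl\|\E[\bar\Lambda_t|\Xi]\bigr\|^2
    &\le t\,\|\bar\Lambda_t\|^2+O(\theta^4),\label{eq:corr1}\\
  \|\bar\Lambda_t\|^2
    &\le t\,\bigl\|\E[\Lambda|B,Z_t]\bigr\|^2+O(\theta^2).\label{eq:corr2}
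\end{align}
\end{lemma}
\begin{IEEEproof}
Let $N$ be standard Gaussian and independent of everything else. Put
$T_s=\sqrt s\,\bar\Lambda_t+N$ and $\rho=\sqrt\epsilon=\theta^4$. We have
\begin{equation}\label{eq:c0}
  I(T_s;Z_t)\le\tfrac12sd\,\|\bar\Lambda_t\|^2 .
\end{equation}
Since $\E[\bar\Lambda_t|T_s]=\E[\Lambda|T_s]$, it follows from
\eqref{eq:T2} that $\|\E[\bar\Lambda_t|T_s]\|^2=O(\rho)$ for $s\le\rho$.
Hence
\begin{align}
  I(T_\rho;Z_t)&\ge\tfrac12\rho d\,
    \bigl(\|\bar\Lambda_t\|^2-O(\rho)\bigr),\label{eq:c1}\\
  I(T_\rho;Z_t|\Xi)&\le\tfrac12\rho d\,
    \bigl(\|\bar\Lambda_t\|^2-\|\E[\bar\Lambda_t|\Xi]\|^2\bigr).
    \label{eq:c2}
\end{align}
Here \eqref{eq:c1} is by the I-MMSE relation, and \eqref{eq:c2} by the
capacity bound for the Gaussian channel. The difference of the left-hand
sides is $I(T_\rho;\Xi)$. Bounding it by Lemma~\ref{lem:sdpi} and
\eqref{eq:c0}, and dividing by $\rho d/2$, proves \eqref{eq:corr1}.

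For \eqref{eq:corr2}, draw $m=\lceil1/\epsilon\rceil$ conditionally
independent samples $A^{(1)},\ldots,A^{(m)}$ from the law of $A$ given
$(B,Z_t)$. Then $\Xi=(B,A^{(1)},\ldots,A^{(m)})$ is a companion, because
$I(\Xi;Z_t|B)\le m\,I(A;Z_t|B)$ and \eqref{eq:AZB} holds. The vector
$\hat\Lambda=\m{M}_2B+m^{-1}\sum_j\m{M}_1A^{(j)}$ is a function of $\Xi$,
and
\[
  \E[\hat\Lambda|Z_t]=\bar\Lambda_t,\qquad
  \|\hat\Lambda\|^2=\bigl\|\E[\Lambda|B,Z_t]\bigr\|^2+O(\epsilon).
\]
By \eqref{eq:corr1},
\[
  \|\bar\Lambda_t\|^2=\bigl\langle\hat\Lambda,\E[\bar\Lambda_t|\Xi]\bigr\rangle
  \le\sqrt t\,\|\hat\Lambda\|\,\|\bar\Lambda_t\|+O(\theta^2)
  \le\tfrac12t\|\hat\Lambda\|^2+\tfrac12\|\bar\Lambda_t\|^2+O(\theta^2),
\]
which proves \eqref{eq:corr2}.
\end{IEEEproof}

\subsection{The main inequality}

Introduce the two defects
\begin{equation}
  \set{E}_1=\frac1{\theta^2}\int_0^\theta\|\beta_t-\bar V_t\|^2\,\mathrm{d}t,
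  \qquad
  \set{E}_2=\frac1{\theta^2}\int_0^\theta
   \bigl(t\|V\|^2-\|\bar V_t\|^2\bigr)\,\mathrm{d}t .
\end{equation}
By \eqref{eq:corr2}, $\|\bar V_t\|^2=O(\theta)$ and
$\set{E}_2\ge-O(\theta)$. By \eqref{eq:phi} and \eqref{eq:corr2},
\[
  \|\beta_t\|^2+\|\bar V_t\|^2\le\phi(t)+t\phi'(t)+O(\theta^2),
\]
and $\phi(t)+t\phi'(t)$ integrates to $\theta\phi(\theta)$. The
parallelogram law therefore gives
\begin{equation}\label{eq:J1}
  \set{J}\le\frac{\phi(\theta)}{\theta}-\tfrac12\set{E}_1+O(\theta).
\end{equation}
Writing $\beta_t+\bar V_t=2\bar V_t+(\beta_t-\bar V_t)$ and using the
Cauchy-Schwarz Inequality gives
\begin{equation}\label{eq:J2}
  \set{J}\le\|V\|^2-2\set{E}_2+O\bigl(\sqrt{\set{E}_1}\bigr)
   +\tfrac12\set{E}_1 .
\end{equation}
We add \eqref{eq:J1} to $\sigma^4$ times \eqref{eq:J2}, substitute into
\eqref{eq:Phi2}, and absorb the square root by the arithmetic-geometric mean
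inequality:
\begin{equation}\label{eq:key}
  \Phi\le-\tfrac14\set{E}_1-2\sigma^4\set{E}_2
   +\sigma^6\langle V,\m{C}'B\rangle+O(\sigma^8).
\end{equation}
Together with \eqref{eq:assume}, this shows that
\begin{equation}\label{eq:defects}
  \set{E}_1=O(\sigma^6),\qquad \set{E}_2=O(\sigma^2),\qquad
  \Phi\le\sigma^6\bigl(\langle V,\m{C}'B\rangle+O(\sigma^2)\bigr).
\end{equation}

\subsection{From small defects to a projection}

It remains to bound $\langle V,\m{C}'B\rangle$. We do so in five steps.

\textbf{Step 1: the state is estimated almost as well as possible.}
Let $a(t)=\|\bar A_t\|^2$. By \eqref{eq:corr2}, $a(t)\le t+O(\theta^2)$.
Choose an absolute $c>0$ with $\m{H}^\top\m{H}\succeq c\,\m{I}$. Applying
\eqref{eq:corr2} to $(\m{H}^\top\m{H}-c\,\m{I})^{1/2}(B-A)$ gives
\[
  c\,\bigl(t\|B-A\|^2-\|\bar B_t-\bar A_t\|^2\bigr)
  \le t\|V\|^2-\|\bar V_t\|^2+O(\theta^2).
\]
Since $\bar B_t=Z_t/(1+t)+\epsilon\beta_t$,
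\[
  \|\bar B_t-\bar A_t\|^2=a(t)+\langle B-2A,\bar B_t\rangle
  =a(t)+t\,\langle B-2A,B\rangle+O(\theta^2),
\]
while $\|B-A\|^2=1+\langle B-2A,B\rangle$. The bound on $\set{E}_2$ thus
yields
\begin{equation}\label{eq:aint}
  \int_0^\theta\bigl(t-a(t)\bigr)\,\mathrm{d}t=O(\sigma^2\theta^2).
\end{equation}

\textbf{Step 2: the estimate is almost linear in the noise.}
By Bayes' rule, the Jacobian of $z\mapsto\E[A|Z_t=z]$ is
$\Cov(A,U|Z_t=z)$. Since $Z_t$ is a sufficient statistic for the path up to
time $t$, the process $\bar A_t$ is a martingale, and It\^o's formula gives
\begin{equation}\label{eq:aprime}
  a'(t)=\E\,\bigl|\Cov(A,U|Z_t)\bigr|_2^2 .
\end{equation}
Now condition on $(A,B)$ and expand $\bar A_t$ in Hermite polynomials of the
Gaussian vector $W_t$:
\begin{equation}\label{eq:hermite}
  \bar A_t=\E[\bar A_t|A,B]+\m{L}_tW_t+r_t,\qquad
  \m{L}_t=\E\bigl[\Cov(A,U|Z_t)\,\big|\,A,B\bigr].
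\end{equation}
Here $r_t$ collects the terms of degree at least two, and the formula for
$\m{L}_t$ follows from Gaussian integration by parts. The constant term has
squared norm $O(\theta^2)$ by \eqref{eq:corr1}. The part of degree $j$
contributes its squared norm to $a(t)$ and, by \eqref{eq:aprime}, $j$ times
its squared norm to $ta'(t)$. Hence
$\|r_t\|^2\le ta'(t)-a(t)+O(\theta^2)$, and by \eqref{eq:aint}
\[
  \int_0^\theta\|r_t\|^2\,\mathrm{d}t
  \le\theta a(\theta)-2\int_0^\theta a(t)\,\mathrm{d}t+O(\theta^3)
  \le O(\sigma^2\theta^2).
\]
We can therefore fix a $t\in[\theta/2,\theta]$ at which
\begin{equation}\label{eq:goodt}
  \|\beta_t-\bar V_t\|^2+|t-a(t)|+\|r_t\|^2=O(\sigma^2t).
\end{equation}

\textbf{Step 3: $\m{H}(\m{I}-\m{L}_t)$ is almost symmetric.}
As a function of $Z_t$, the vector
\[
  \beta_t+\bar V_t=\epsilon^{-1}\bigl(\bar U_t-Z_t/(1+t)\bigr)
\]
has the symmetric Jacobian $\epsilon^{-1}(\Cov(U|Z_t)-\m{I}/(1+t))$. The
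coefficient of $W_t$ in its Hermite expansion is thus a symmetric random
matrix, which we call $2\m{S}$. By \eqref{eq:goodt}, and because
$\|\bar B_t-Z_t\|=O(t^{3/2})$,
\[
  \bigl\|\beta_t+\bar V_t-2\m{H}(Z_t-\bar A_t)\bigr\|^2=O(\sigma^2t).
\]
Keeping only the part of degree one, we obtain
\begin{equation}\label{eq:sym}
  \E\,\bigl|\m{S}-\m{H}(\m{I}-\m{L}_t)\bigr|_2^2=O(\sigma^2).
\end{equation}

\textbf{Step 4: $\m{L}_t$ is almost orthogonal.}
Write
\[
  \Cov(A,B|Z_t)=\Cov(A|Z_t)^{1/2}\,\m{K}_0\,\Cov(B|Z_t)^{1/2},
\]
where $\m{K}_0$ has operator norm at most one. Since
$I(A,B;Z_t)=O(\theta d)$, \eqref{eq:T2} shows that
$\E|\Cov(A,B|Z_t)-\m{K}_0|_1=O(\sqrt\theta)$. Replacing $B$ by $U$ adds
$O(\epsilon)$. The contraction $\m{K}=\E[\m{K}_0|A,B]$ thus satisfies
\begin{equation}\label{eq:LK}
  \E\,|\m{L}_t-\m{K}|_1=O(\sigma^4).
\end{equation}

To show that most singular values of $\m{K}$ are close to one, let
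$\rho=\sigma^2$ and $T=\sqrt{\rho/t}\,\bar A_t+N$, with $N$ independent and
standard Gaussian. By \eqref{eq:T2} and \eqref{eq:goodt},
\begin{equation}\label{eq:lower}
  \frac2d\,I(T;A)\ge\frac{\langle A,T\rangle^2}{\|T\|^2}
  =\frac{\rho\,a(t)^2/t}{1+\rho\,a(t)/t}
  \ge\rho t\,\bigl(1-O(\sigma^2)\bigr).
\end{equation}
In the other direction,
\begin{align}
  \frac2d\,I(T;Z_t|A,B)
  &\le\E\,\tau\Bigl(\log\bigl(\m{I}+\rho\m{L}_t\m{L}_t^\top
     +(\rho/t)\Cov(r_t|A,B)\bigr)\Bigr)\label{eq:u1}\\
  &\le\E\,\tau\bigl(\log(\m{I}+\rho\m{L}_t\m{L}_t^\top)\bigr)
     +O(\rho\sigma^2)\label{eq:u2}\\
  &\le\rho\,\bigl(\E|\m{K}|_2^2+O(\sigma^2)\bigr).\label{eq:u3}
\end{align}
Here \eqref{eq:u1} follows from \eqref{eq:hermite} and the maximum-entropy
bound, and \eqref{eq:u2} from \eqref{eq:goodt}. For \eqref{eq:u3} we use
\eqref{eq:LK}: the function $x\mapsto\log(1+\rho x^2)$ is
$\sqrt\rho$-Lipschitz and at most $\rho x^2$, and by Mirsky's inequality the
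ordered singular values of $\m{L}_t$ and $\m{K}$ differ on average by at
most $|\m{L}_t-\m{K}|_1$.

Since $I(T;Z_t)=I(T;A,B)+I(T;Z_t|A,B)$, Lemma~\ref{lem:sdpi} gives
\[
  I(T;A)\le I(T;A,B)\le t\,\bigl(1+O(\theta)\bigr)\,I(T;Z_t|A,B)
  +O(\epsilon d).
\]
Comparing this with \eqref{eq:lower} and \eqref{eq:u3} yields
$\E|\m{K}|_2^2\ge1-O(\sigma^2)$. Let $\m{O}$ be an orthogonal polar factor
of $\m{K}$. Then $|\m{O}-\m{K}|_1=1-|\m{K}|_1\le1-|\m{K}|_2^2$, so
\begin{equation}\label{eq:LO}
  \E\,|\m{L}_t-\m{O}|_1=O(\sigma^2).
\end{equation}

\textbf{Step 5: the projection.}
Let $\m{M}$ be the symmetric part of $\m{H}(\m{I}-\m{O})$, and let
$\m{X}=\m{R}^{-1}\m{M}\m{R}^{-1}$. Both are bounded. By \eqref{eq:sym} and
\eqref{eq:LO},
\begin{equation}\label{eq:MO}
  \E\,|\m{H}-\m{M}-\m{H}\m{O}|_1=O(\sigma),
\end{equation}
so \eqref{eq:riccati} gives $\E|\Psi(\m{X})|_1=O(\sigma)$. If $u$ is a unit
eigenvector of $\m{X}$ with eigenvalue $x$, then
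\[
  u^\top\Psi(\m{X})\,u=(x^2-x)\,u^\top\m{R}^2u,\qquad u^\top\m{R}^2u\ge1 .
\]
Hence $|\m{X}^2-\m{X}|_1\le|\Psi(\m{X})|_1$. Let $\Pi$ be the spectral
projection of $\m{X}$ for $(1/2,\infty)$. The distance from $x$ to $\{0,1\}$
is at most $2|x^2-x|$, so
\begin{equation}\label{eq:XPi}
  \E\,|\m{X}-\Pi|_1=O(\sigma).
\end{equation}
Consequently $\E|\Psi(\Pi)|_1=O(\sigma)$, and by \eqref{eq:psiproj} also
$\E|\Pi^\perp\m{F}\Pi|_1=O(\sigma)$. Since this matrix is bounded,
\begin{equation}\label{eq:almostinv}
  \E\,|\Pi^\perp\m{F}\Pi|_2=O(\sqrt\sigma)=O(\delta^2/k).
\end{equation}

Finally, $\E[AB^\top]=\E\Cov(A,B|Z_t)+\E[\bar A_t\bar B_t^\top]$ is within
$O(\theta)$ of $\E\m{L}_t$ in $|\cdot|_1$. By \eqref{eq:moment},
$\E[BB^\top]$ is within $O(\epsilon)$ of $\m{I}$. Combining these with
\eqref{eq:LO}, \eqref{eq:MO}, and \eqref{eq:XPi} gives
\[
  \bigl|\E[VB^\top]-\m{R}\,\E[\Pi]\,\m{R}\bigr|_1=O(\sigma).
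\]
By Lemma~\ref{lem:invariant} and \eqref{eq:almostinv},
\[
  \langle V,\m{C}'B\rangle=\E\,\tau(\m{C}\Pi)+O(\sigma)
  \le\delta k^{-2}\omega_n+O(\delta^2).
\]
In view of \eqref{eq:defects}, this establishes \eqref{eq:converse} and
completes the proof of Theorem~\ref{thm:gauss}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:reduction}

An \emph{entropy problem} consists of a rational law $P_S$, a rational
memoryless channel from $\Omega=(X,S)$ to $J$, a function $Z$ of $J$, a
rational reward $c(x,s)$, and a rational $\mu\ge1$. All its alphabets are
finite. With $S^n$ IID according to $P_S$, define
\begin{equation}\label{eq:Gamma}
  \Gamma_n=\max_{P_{X^n|S^n}}\frac1n\Bigl(I(\Omega^n;J^n)
   -\mu I(\Omega^n;Z^n)+\sum_{i=1}^n\E\,c(\Omega_i)\Bigr),\qquad
  \Gamma=\sup_n\Gamma_n .
\end{equation}
We first turn the Gaussian problem into an entropy problem, and then turn
entropy problems into broadcast channels.

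\subsection{Finite alphabets}

\begin{proposition}\label{prp:finite}
Given $\m{G}$ and $\delta$, an algorithm can construct an entropy problem
such that, for every $n$,
\begin{equation}\label{eq:finite}
  \Gamma_n=\tfrac12k\theta\epsilon^2\sigma^6
   \bigl(\delta k^{-2}\omega_n+O(\delta^2)\bigr).
\end{equation}
\end{proposition}
\begin{IEEEproof}
Split $\Reals$ into $m$ intervals of equal Gaussian measure, and thereby
$\Reals^k$ into $m^k$ cells. The state is a uniformly random cell, and the
input is a cell. The channel draws $A_i$ and $B_i$ independently from the
standard Gaussian law conditioned on the cells $S_i$ and $X_i$. It forms
$Z_i$ as in \eqref{eq:Zt} and, for the moment, outputs $J_i=(B_i,Z_i)$
unquantized. Every $P_{X^n|S^n}$ then produces an admissible pair $(A,B)$.

Let $d_J(x,s)$ and $d_Z(x,s)$ be the divergences of the one-letter output
laws given $(x,s)$ from the corresponding laws under $Q$. They are finite,
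and
\begin{equation}\label{eq:golden}
  I(\Omega^n;J^n)=\sum_i\E\,d_J(\Omega_i)-D(P_{BZ}\|Q_{BZ}),
\end{equation}
with an analogous identity for $Z$. Choose $\mu=(1+\sigma^4)/(2\theta)$ and
\[
  c=\mu d_Z-d_J+\tfrac12\theta\epsilon^2\,
   \E\bigl[\sigma^6V_i^\top\m{C}'B_i-\sigma^4V_i^\top V_i
   \,\big|\,\Omega_i=\cdot\,\bigr].
\]
The objective in \eqref{eq:Gamma} then equals
$\frac12k\theta\epsilon^2\Phi(A,B)$, so \eqref{eq:converse} gives the upper
bound in \eqref{eq:finite}.

For the lower bound, take $\m{L}$ from Theorem~\ref{thm:gauss}. Let $B'$ be
standard Gaussian, let $A'=\m{L}B'$, and let $S^n$ and $X^n$ be the cells of
$A'$ and $B'$. The resulting $A$ and $B$ are each standard Gaussian. The
distances $\|A-A'\|$ and $\|B-B'\|$ depend only on $m$ and tend to zero as
$m$ grows. We choose $m$ so that they are below $\epsilon^2/2$, and apply
\eqref{eq:direct}.

Next we quantize $B_i$ and $Z_i$ separately, along a refining sequence of
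finite partitions that generates the Borel sets. By \eqref{eq:golden} and
data processing, each mutual information decreases by at most $n$ times the
largest decrease of the corresponding one-letter divergence. These decreases
tend to zero. All the one-letter quantities are explicit integrals with
Gaussian tails, so a sufficiently fine partition can be found by search.

Finally we round $c$ and the transition law to rationals. A change of at
most $\xi\le1/2$ in total variation changes each $n$-letter output entropy,
conditional on $\Omega^n$ or not, by at most
$n(H_{\mathrm b}(\xi)+\xi\log L)$, where $H_{\mathrm b}$ is the binary
entropy function and $L$ is the size of the output alphabet. This follows by
coupling the outputs letter by letter. All these errors can thus be made as
small as \eqref{eq:finite} requires, uniformly in $n$.
\end{IEEEproof}

\subsection{The broadcast channel}

\begin{proposition}\label{prp:channel}
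An algorithm that approximates $\set{C}$ to any desired accuracy for all
rational channels \eqref{eq:channel} yields one that approximates $\Gamma$
to any desired accuracy.
\end{proposition}

We append two components to $J$. In the first, the state is multiplied by a
coefficient that only the strong receiver knows. That such fading defeats
precoding is familiar from the Gaussian setting \cite{gs}. The second
converts the reward into rate, in the spirit of the constraint removal in
\cite{hll}.

\begin{IEEEproof}
Fix a rational $\xi>0$ and a positive rational law $q$ on the alphabet of
$Z$. Put $e(x,s)=D(P_{Z|\Omega=(x,s)}\|q)$. Choose a large rational $\kappa$
and positive integers $w(x,s)$ with
\begin{equation}\label{eq:w}
  \bigl|\log w-(\kappa+\mu e-c)\bigr|\le\xi,
\end{equation}
and let $w_*=\max w$. Choose a prime $p\ge|\set{S}|\max\{1,1/\xi\}$, and
regard the state alphabet $\set{S}$ as a subset of $\mathbb{F}_p$.

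\textbf{Channel:} The input is $(X,K,K')$, with $K\in\mathbb{F}_p$ and
$K'\in\mathbb{Z}_{w_*}$. The strong receiver observes
\begin{equation}
  Y=\bigl(J,\;F,\;K+FS,\;K'+N\bigr).
\end{equation}
Here $F$ is uniform on $\mathbb{F}_p$, $N$ is uniform on
$\{1,\ldots,w(X,S)\}$, and $J,F,N$ are conditionally independent given
$\Theta=(X,K,K',S)$. The weak receiver observes $Z$, which is a function of
$Y$. Define
\[
  \Gamma(q)=\max_{(R_y,R_z)\in\set{C}}(R_y+\mu R_z)
   -\log(pw_*)+H(S)+\kappa .
\]
For every law of $\Theta^n$,
\begin{equation}\label{eq:IY}
  I(\Theta^n;Y^n)\le I(\Omega^n;J^n)+n\log(pw_*)-\sum_i\E\log w(\Omega_i),
\end{equation}
with equality when $(K^n,K'^n)$ is uniform and independent of $\Omega^n$.

\textbf{Upper bound:} Fix a code of length $n$, and let $M=(M_y,M_z)$. Given
$M$, the sequence $K^n$ is a function of $S^n$. Two state sequences at
Hamming distance $j$ produce the same $(K_i+F_iS_i)_{i\le n}$ with
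probability at most $p^{-j}$ over $F^n$. The expected number of state
sequences consistent with $(M,Y^n)$ is therefore at most
$(1+|\set{S}|/p)^n$. By Jensen's Inequality, $H(S^n|M,Y^n)\le n\xi$, so
\begin{equation}\label{eq:fading}
  I(\Theta^n;Y^n|M)\ge nH(S)-n\xi .
\end{equation}
By Fano's Inequality,
\begin{align}
  nR_y-o(n)&\le I(M_y;Y^n|M_z)
    =I(\Theta^n;Y^n|M_z)-I(\Theta^n;Y^n|M),\label{eq:Ry}\\
  nR_z-o(n)&\le I(M_z;Z^n)
    \le\sum_i\E\,e(\Omega_i)-I(\Omega^n;Z^n|M_z).\label{eq:Rz}
\end{align}
Given $M_z$, the states are still IID, so \eqref{eq:Gamma} applies to each
conditional law. Combining \eqref{eq:w} and
\eqref{eq:IY}--\eqref{eq:Rz} gives
\begin{equation}\label{eq:up}
  \Gamma(q)\le\Gamma+2\xi .
\end{equation}

\textbf{Lower bound:} Take a law achieving $\Gamma_n$, and let $\bar P$ be
the average of the laws of $Z_1,\ldots,Z_n$. Concatenate $j$ independent
copies, and permute the $\ell=jn$ letters by an independent uniform
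permutation $U_0$. The resulting $S^\ell$ is IID and independent of $U_0$.
Let $(K^\ell,K'^\ell)$ be uniform and independent of everything else.

We apply \eqref{eq:inner} to the $\ell$-fold product channel with
$U_1=\Theta^\ell$. It shows that the rates given by
\[
  \ell R_y=I(\Theta^\ell;Y^\ell|U_0)-\ell H(S),\qquad
  \ell R_z=I(\Omega^\ell;Z^\ell)-j\,I(\Omega^n;Z^n)
\]
are achievable. Both are nonnegative: the first by the equality case of
\eqref{eq:IY} and $p\ge|\set{S}|$, and the second because it equals
$I(U_0;Z^\ell)$.

The sequence $Z^\ell$ is uniform given its type, and its type converges in
probability to $\bar P$ as $j\to\infty$. Hence $H(Z^\ell)/\ell\to H(\bar P)$,
that is,
\[
  \frac1\ell\,I(\Omega^\ell;Z^\ell)\to
  \frac1n\sum_{i=1}^n\E\,e(\Omega_i)-D(\bar P\|q).
\]
Using \eqref{eq:w} and the equality case of \eqref{eq:IY}, we obtain
\begin{equation}\label{eq:down}
  \Gamma(q)\ge\Gamma_n-\xi-\mu D(\bar P\|q).
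\end{equation}

Now let $q$ range over a finite grid that is so fine that every law $\bar P$
has $\mu D(\bar P\|q)\le\xi$ for some grid point. By \eqref{eq:up} and
\eqref{eq:down}, the largest $\Gamma(q)$ is within $2\xi$ of $\Gamma$.
\end{IEEEproof}

\subsection{Conclusion of the proof}

Suppose that the algorithm described in Theorem~\ref{thm:main} exists. The
$\ell$-fold product of a channel \eqref{eq:channel} is again such a channel,
and its capacity region is $\ell\,\set{C}$. Running the algorithm on the
product thus approximates $\set{C}$ to within $\Delta/\ell$. By
Proposition~\ref{prp:channel} we can then approximate $\Gamma$. By
Proposition~\ref{prp:finite} this determines $\omega$ to within
$O(k^2\delta)$, for any small $\delta$ that we choose. By
Proposition~\ref{prp:omega} we could then decide the halting problem. This
proves Theorem~\ref{thm:main}.

\section{An Example}\label{sec:example}

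The gain from mixing the letters of a block can be seen without any appeal
to undecidability. Let $k=3$, and let $\m{G}$ have diagonal entries $1/3$
and off-diagonal entries $-1/6$. Then
\[
  \sum_{a,b}\m{G}_{ab}\,\tau(\m{P}_a\m{P}_b)
  =\frac16\sum_{a<b}|\m{P}_a-\m{P}_b|_2^2 .
\]
For $n=1$ each projection is $0$ or $1$. At most two of the three pairs can
differ, so $\omega_1=1/3$. For $n=2$, project onto three lines in the plane
at mutual angles of $60^\circ$. Each squared distance is $3/4$, so
$\omega_2\ge3/8$.

By Proposition~\ref{prp:finite}, $\Gamma_2>\Gamma_1$ for all sufficiently
small $\delta$. The better encoder applies to two consecutive state letters
an orthogonal map that mixes them, and it can do so because it knows the
second state letter before it sends the first input.

\appendices

\section{Proof of Proposition~\ref{prp:omega}}\label{app:omega}

We use the following form of $\mathrm{MIP}^*=\mathrm{RE}$; see \cite{mipre}
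and \cite[Th.~1.1]{bcv}. An algorithm maps each Turing machine to a finite
set of questions, an answer set $\{1,\ldots,r\}$, a rational law $\pi$ on
pairs of questions, and a $\{0,1\}$-valued predicate $\chi$, with this
property. The supremum $v$ of
\begin{equation}\label{eq:game}
  \sum_{x,y,a,b}\pi(x,y)\,\chi(x,y,a,b)\,\tau(\m{P}^x_a\m{P}^y_b),
\end{equation}
over finite-dimensional projections with $\sum_a\m{P}^x_a=\m{I}$ for every
$x$, equals $1$ if the machine halts and is at most $1/2$ otherwise. We may
take the projections to be real, because viewing $\mathbb{C}^n$ as
$\Reals^{2n}$ preserves these normalized traces.

We remove the constraints by a penalty; a related reduction to two-outcome
measurements appears in \cite{russell}. Subtract
$\lambda\sum_x|\sum_a\m{P}^x_a-\m{I}|_2^2$ from \eqref{eq:game}, where
$\lambda\ge r^2$ is an integer. Let $v_\lambda$ be the supremum of the
result over unconstrained projections. Since
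$\tau(\m{P})=\tau(\m{P}\m{P})$, the number $v_\lambda$ is a known affine
function of $\omega$ for a suitable $\m{G}$. Clearly $v_\lambda\ge v$.

Conversely, consider projections at which the penalized objective is
nonnegative. Fix $x$, drop it from the notation, and put
$\m{Y}=\sum_a\m{P}_a$. Since \eqref{eq:game} is at most $r^2$, we have
$|\m{Y}-\m{I}|_2\le\eta\triangleq r/\sqrt\lambda$. Hence
\[
  \sum_{a\ne b}|\m{P}_a\m{P}_b|_2^2=\tau(\m{Y}^2-\m{Y})\le r\eta .
\]
With $\m{Z}=\sum_bb\,\m{P}_b$, it follows that
$|(\m{Z}-a\m{I})\m{P}_a|_2\le r^2\sqrt{r\eta}$.

Let $\m{Q}_a$ be the spectral projection of $\m{Z}$ for the reals whose
nearest point in $\{1,\ldots,r\}$ is $a$, with ties broken downward. Then
$\sum_a\m{Q}_a=\m{I}$. Both $|\m{Q}_a^\perp\m{P}_a|_2$ and, for $b\ne a$,
$|\m{Q}_b\m{P}_a|_2$ are at most $2r^2\sqrt{r\eta}$. From
\[
  \m{Q}_a-\m{P}_a=\m{Q}_a(\m{I}-\m{Y})+\sum_{b\ne a}\m{Q}_a\m{P}_b
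   -\m{Q}_a^\perp\m{P}_a
\]
we obtain $|\m{Q}_a-\m{P}_a|_2=O(r^4\lambda^{-1/4})$. Replacing each
$\m{P}^x_a$ by $\m{Q}^x_a$ in \eqref{eq:game} shows that
$v_\lambda\le v+O(r^6\lambda^{-1/4})$. An approximation of $\omega$ thus
yields one of $v$, which decides whether the machine halts.

\section{Proof of Lemma~\ref{lem:invariant}}\label{app:invariant}

Let $\Pi_0$ be a projection, and let $\Pi$ project onto the image of its
range under $\m{T}$. If the columns of $\m{U}$ are an orthonormal basis of
the range of $\Pi_0$, then
\begin{equation}\label{eq:expand}
  \Pi=\m{T}\m{U}(\m{U}^\top\m{T}^2\m{U})^{-1}\m{U}^\top\m{T}
  =\Pi_0+\delta\,(\m{E}\Pi_0+\Pi_0\m{E}-2\Pi_0\m{E}\Pi_0)+O(\delta^2)
\end{equation}
in operator norm.

Suppose first that $\Pi_0$ is block-diagonal with blocks
$\m{P}_1,\ldots,\m{P}_k$. Its range is invariant under $\m{D}$, so
$\Pi^\perp\m{F}\Pi=0$. The $(a,b)$ block of the coefficient of $\delta$ in
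\eqref{eq:expand} is $(\m{P}_a+\m{P}_b-2\m{P}_a\m{P}_b)/k$, which vanishes
for $a=b$. By \eqref{eq:FC},
\begin{align}
  \tau(\m{C}\Pi)
  &=\frac1k\sum_a\m{C}_{aa}\,\tau(\m{P}_a)
   +\frac\delta{k^2}\sum_{a\ne b}\m{C}_{ab}\,
    \tau(\m{P}_a+\m{P}_b-2\m{P}_a\m{P}_b)+O(\delta^2)\nonumber\\
  &=\frac\delta{k^2}\sum_{a,b}\m{G}_{ab}\,\tau(\m{P}_a\m{P}_b)
   +O(\delta^2).\label{eq:value}
\end{align}
Choosing projections that achieve $\omega_n$ proves the first claim.

Now let $\Pi$ be arbitrary, let $\eta=|\Pi^\perp\m{F}\Pi|_2$, and let
$\Pi_0$ project onto the image of the range of $\Pi$ under $\m{T}^{-1}$.
Then
\[
  \Pi_0^\perp\m{D}\Pi_0
  =\Pi_0^\perp\m{T}^{-1}(\Pi^\perp\m{F}\Pi)\,\m{T}\Pi_0,
\]
so $|\m{D}\Pi_0-\Pi_0\m{D}|_2=O(\eta)$. The diagonal entries of $\m{D}$ are
at least $1/k$ apart, so $\Pi_0$ is within $O(k\eta)$ of its block-diagonal
part in $|\cdot|_2$. Round the eigenvalues of that part to $\{0,1\}$. The
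result is block-diagonal and, by the Hoffman-Wielandt Inequality, is a
nearest projection to that part. It is hence within $O(k\eta)$ of $\Pi_0$.
Substituting it for $\Pi_0$ on the right-hand side of \eqref{eq:expand}
changes $\tau(\m{C}\Pi)$ by $O(\delta^2+k\eta)$, and \eqref{eq:value} proves
the second claim.

\end{document}
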